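# The approximability of Time-Window TSP is √log n, up to log log factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Time-Window TSP (orienteering with time windows), a vehicle moves in a metric space and collects the reward of each job that it visits during the job's time window. Since 2004, the best polynomial-time approximation ratio for general instances has been $O(\log^2 n)$, and only APX-hardness was known. We give a deterministic polynomial-time $O(\sqrt{\log n\,\log\log n})$-approximation. We also prove a nearly matching lower bound, even on trees. Every constant ratio is NP-hard, and ratio $(\log n)^{1/2-\varepsilon}$ is impossible unless NP has quasi-polynomial-time algorithms.

## 1. Introduction

An instance of **TW-TSP** consists of a metric $d$ and $n$ jobs. Job $v$ has a location $p_v$, a window $[r_v,D_v]$ and a reward $\pi_v\ge 0$. All numbers are integers written in binary, and jobs may share a location.

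A *state* is a pair (location, integer time). Write $(p,t)\preceq(p',t')$ if $t'-t\ge d(p,p')$. This relation is transitive. A *schedule* is a sequence of distinct jobs $v_j$ with times $t_j$ in their windows, such that $(p_{v_1},t_1)\preceq(p_{v_2},t_2)\preceq\cdots$. The goal is to maximize the total reward of a schedule.

To require a start at $(a,0)$ and an end at $(z,T)$, intersect each window with $[d(a,p_v),\,T-d(p_v,z)]$. So this formulation includes the versions with depots. Logarithms are base 2.

### Previous results

- Bansal, Blum, Chawla and Meyerson [BBCM04] gave a polynomial-time $O(\log^2 n)$-approximation. They obtained $O(\log n)$ for Deadline TSP, the rooted case with no release times.
- Chekuri, Korula and Pál [CKP12] obtained $O(\max\{\log \mathrm{OPT},\log (L_{\max}/L_{\min})\})$ for unit rewards, and also $O(\log L_{\max})$. Here $L_{\max}$ and $L_{\min}$ are the extreme window lengths. Chawla and Christou [CC23] refined the second bound to $O(\log\min\{\Delta,L_{\max}\})$, where $\Delta$ is the diameter.
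- Chekuri and Pál [CP05] achieved $O(\log\mathrm{OPT})$ in quasi-polynomial time, and a variant of their algorithm saves a log log factor. Chekuri and Korula [CK07, Conjecture 1] conjectured that $O(\log\mathrm{OPT})$ is achievable in polynomial time, in both undirected and directed graphs.
- Friggstad and Swamy [FS21] gave a constant-factor approximation for Deadline TSP in time $n^{O(\log (n\Delta))}$.
- To our knowledge, the best lower bound was APX-hardness, inherited from orienteering [BCK+07].

For the more general submodular orienteering problem, near-logarithmic hardness is known [CP05], and the best polynomial-time ratio is $2^{O(\sqrt{\log n\log\log n})}$ [Roh26].

### New results

**Theorem 1.** TW-TSP has a deterministic polynomial-time $O(\sqrt{\log m\,\log\log m})$-approximation, where $m\ge4$ is any upper bound on the number of jobs in some optimal schedule. In particular, the ratio is $O(\sqrt{\log n\,\log\log n})$.

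**Theorem 2.** The following hold even for tree metrics, unit rewards, and distances and times bounded by $O(n)$.

1. For every constant $C$, it is NP-hard to approximate TW-TSP within $C$.
2. For every $\varepsilon\in(0,1/2)$, no quasi-polynomial-time algorithm has ratio $O((\log n)^{1/2-\varepsilon})$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$.
3. Under the Exponential Time Hypothesis, no polynomial-time algorithm has ratio $o(\sqrt{\log n}/\log\log n)$.

Theorem 1 proves the undirected case of the Chekuri–Korula conjecture with a stronger bound. It also improves the best quasi-polynomial-time ratio for TW-TSP and the best polynomial-time ratio for Deadline TSP. Under ETH, our two bounds differ by a factor of $O((\log\log n)^{3/2})$. The exponent in the running time is large, and we have not optimized it.

### Why a square root appears

Suppose the windows have $H$ different scales. A route that serves the short windows may return to the same places, and so count long-window jobs repeatedly. Over $k$ scales, this multiplicity can be held to $O(k)$.

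At every $k$-th scale, our algorithm abandons the shorter windows with probability $1/k$ and serves long-window jobs instead. This thinning also removes most of the repetitions, so the factor $k$ is lost only once. Short windows survive with constant probability when $k^2\approx H$. The lower bound forces the same trade-off, $k+H/k$, on every schedule.

We build on several known ideas. The set system of Section 2.1 follows Lund–Yannakakis [LY94] and Feige [Fei98]. Recursive composition analyzed as a critical branching process comes from Halperin–Krauthgamer [HK03]. Section 3.3 adapts recursive greedy [CP05], and Section 3.4 uses a dynamic program in the style of [BBCM04, CK07]. Telescoping logarithms of volume ratios is familiar from [FRT04].

Sections 2 and 3 are independent and use separate notation.

## 2. Hardness

**Proposition 3.** Given a 3SAT formula of size $N$ and an integer $k\ge2$, one can construct in time $N^{O(k^2\log k)}$ a number $W$ and a unit-reward tree instance with the following properties.

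- It has $n\ge2^{k^2}$ jobs, and all its numbers are $O(n)$.
- If the formula is satisfiable, then $\mathrm{OPT}>k^2W$.
- Otherwise, $\mathrm{OPT}\le 26kW$.

*Proof of Theorem 2 from Proposition 3.* A $k/26$-approximation decides satisfiability. For part 1, take $k$ constant.

For part 2, take $k=\lceil(\log N)^{1/\varepsilon}\rceil$. Then $\log n=O(k^{2+\varepsilon}\log k)$, which is polylogarithmic in $N$, and $(\log n)^{1/2-\varepsilon}=o(k)$.

For part 3, take $k=\lceil N^{1/3}\rceil$. Then $k^2\le\log n=O(k^2\log^2k)=o(N)$, so $\sqrt{\log n}/\log\log n=O(k)$. We would decide 3SAT in time $2^{o(N)}$, which contradicts ETH by the sparsification lemma [IPZ01]. ∎

### 2.1 A set system

The PCP theorem and parallel repetition [ALM+98, Raz98] convert the formula, in time $N^{O(\log k)}$, into a Label Cover instance. This is a bipartite multigraph $(\mathcal X,E)$ without isolated vertices, a label set $\mathbb Z_R$ with $R=k^{O(1)}$, and maps $\pi_e:\mathbb Z_R\to\mathbb Z_R$. A labeling $\ell$ satisfies $e=(x,y)$ if $\pi_e(\ell(x))=\ell(y)$. If the formula is satisfiable, some labeling satisfies every edge. Otherwise, every labeling satisfies at most a $k^{-4}$ fraction of the edges.

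Identify the labels with distinct vectors of $\mathbb F_2^{\lceil\log R\rceil}$. Let $Z$ be the set of affine functions from this space to $\mathbb F_2$, and let $U=E\times Z$. For a left vertex $x$, a right vertex $y$ and a label $a$, define
$$S_{x,a}=\{(e,z): e\ni x,\ z(\pi_e(a))=0\},\qquad S_{y,a}=\{(e,z):e\ni y,\ z(a)=1\}.$$
For every $x\in\mathcal X$, the size $s_x=|S_{x,a}|$ does not depend on $a$, and $\sum_x s_x=|U|$. If $\ell$ satisfies every edge, the sets $S_{x,\ell(x)}$ partition $U$.

In the unsatisfiable case, collections of these sets cover $U$ unevenly. We measure this with the convex, nonincreasing functions
$$\psi_g(m)=(1-m/A_g)_+^2,\qquad A_g=1+g/8,$$
where $t_+=\max\{t,0\}$.

**Lemma 4.** Suppose the formula is unsatisfiable, and let $0\le g<k$ be an integer. Take any multiset of the sets $S_{x,a}$. Let $m_u$ be the number of them containing $u$, and let $\bar m=\mathbb E_{u\in U}\,m_u$. Then
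$$\mathbb E_{u\in U}\,\psi_g(m_u)\ge\psi_{g+1}(\bar m)-k^{-2}.$$

*Proof.* Let $L_x$ be the multiset of labels used at $x$. For $e=(x,y)$, put $m_e=(|L_x|+|L_y|)/2=\mathbb E_z\,m_{(e,z)}$.

Call $e$ *bad* if $m_e<A_{g+1}$ and $\pi_e(L_x)$ meets $L_y$. Label each vertex by a random member of its list, or arbitrarily if the list is empty. A bad edge is then satisfied with probability at least $1/(|L_x||L_y|)\ge m_e^{-2}\ge k^{-2}$. So at most a $k^{-2}$ fraction of the edges are bad.

Since $0\le\psi_{g+1}\le1$ and $\psi_{g+1}$ is convex, it suffices to prove
$$\mathbb E_z\,\psi_g(m_{(e,z)})\ge\psi_{g+1}(m_e)$$
for each edge that is not bad. This is trivial if $m_e\ge A_{g+1}$. Otherwise $m_e\le A_g$, because $m_e$ is a multiple of $1/8$.

Let $\alpha_b$ and $\beta_b$ be the multiplicities of label $b$ in $\pi_e(L_x)$ and $L_y$. Then $\alpha_b\beta_b=0$, and
$$m_{(e,z)}=m_e+Y,\qquad Y=\tfrac12\sum_b(\alpha_b-\beta_b)(-1)^{z(b)}.$$
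The variable $Y$ is symmetric. The signs are uniform and pairwise independent, so $\mathbb EY^2=\frac14\sum_b(\alpha_b-\beta_b)^2\ge m_e/2$.

For $t,y\ge0$ we have $\frac12[(t+y)^2+(t-y)_+^2]\ge t^2+y^2/2$. Taking $t=A_g-m_e$ and $y=|Y|$ gives
$$\mathbb E_z\,\psi_g(m_e+Y)\ \ge\ \psi_g(m_e)+\frac{m_e}{4A_g^2}\ \ge\ \psi_{g+1}(m_e).$$
The last step holds because the derivative of $(1-m_e/A)^2$ with respect to $A$ is at most $2m_e/A_g^2$ for $A\ge A_g$. ∎

### 2.2 The instance

Set $H=k^2$, $Q=2H|\mathcal X|$, $B=RQ|U|$ and $W=B^H$. We build $B$-ary hierarchies of height $H$ in both time and space.

**Slots.** A level-$i$ *slot* is a set of $\tau_i$ consecutive integer times, with $\tau_0=3$. For $i\ge1$, it is a sequence of *blocks*, one for each $(x,b)\in\mathcal X\times\mathbb Z_R$. Block $(x,b)$ consists of:

1. a travel period of length $|U|\tau_{i-1}$;
2. $Q$ *rounds*, each made of $s_x$ consecutive level-$(i-1)$ slots;
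3. another travel period of length $|U|\tau_{i-1}$.

A level-$i$ slot thus has $B$ child slots, and $\tau_i=B(1+1/H)\tau_{i-1}$. The time horizon is one level-$H$ slot, of length $\tau_H<9W$.

**Regions.** A level-0 *region* is a root joined by a unit edge to a leaf, called a *site*. For $i\ge1$, a level-$i$ region has a root and $R$ *branches*, indexed by $c\in\mathbb Z_R$. Branch $c$ starts with an edge of length $|U|\tau_{i-1}$ from the root. The far end of this edge is the common root of $Q|U|$ level-$(i-1)$ regions, indexed by $(c,q,u)$ with $q\in[Q]$ and $u\in U$.

A level-$i$ region thus has $B$ child regions and $B^i$ sites. The whole tree is one level-$H$ region.

**Active pairs.** The pair formed by the level-$H$ slot and the level-$H$ region is *active*. Suppose $(J,X)$ is active, and let $J'$ be the $j$-th slot of round $q$ in block $(x,b)$ of $J$. For each branch $c$, the pair $(J',X_{c,q,u})$ is active, where $u$ is the $j$-th element of $S_{x,c-b}$ in a fixed order. No other pairs are active.

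**Jobs.** For each active pair $(J,X)$, at each level $0,\dots,H$, put a unit-reward job with window $J$ at every site of $X$.

We have $W\le n\le(H+1)(BR)^H$ and $B=N^{O(\log k)}$. This gives the size and time bounds of Proposition 3.

### 2.3 Completeness

Let $\ell$ satisfy every edge. We recursively define a tour for each level-$i$ active pair $(J,X)$. It leaves the root of $X$ when $J$ begins and returns $\tau_i$ time units later.

At level 0, go to the site, wait one unit, and return. At a higher level, during block $(x,b)$, go to branch $c=b+\ell(x)$. In each child slot of the block, tour the active child region of that branch. Then return to the root.

For each $(c,q,u)$, exactly one $x$ has $u\in S_{x,\ell(x)}$, and exactly one $b$ has $c=b+\ell(x)$. So each child region is toured exactly once. By induction the top-level tour visits all $W$ sites. At each site it serves $H+1$ jobs, one from each level. Hence $\mathrm{OPT}>k^2W$.

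### 2.4 Soundness

Suppose the formula is unsatisfiable, and fix a schedule. A *visit* is a state at which it serves at least one job. There are at most $\tau_H$ visits. Call $(J,X)$ *touched* if it is active and some visit $(p,t)$ has $p\in X$ and $t\in J$. The parent of a touched pair is touched.

Sites in different branches of a level-$i$ region are more than $2|U|\tau_{i-1}$ apart. A round of a level-$i$ slot lasts at most $|U|\tau_{i-1}$. Therefore:

> (∗) During one round of a level-$i$ slot, the schedule visits at most one branch of any given level-$i$ region.

By downward induction, each slot belongs to at most one touched pair.

Fix a touched pair $(J,X)$ of level $j\ge k$. For a descendant region $Y$ of $X$, let $m(Y)$ count the slots $J'\subseteq J$ for which $(J',Y)$ is touched. Thus $m(X)=1$.

**Lemma 5.** At most a $17/k$ fraction of the level-$(j-k)$ descendants $Y$ of $X$ have $m(Y)>0$.

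*Proof.* Let $Y$ be $X$ or a descendant of $X$, of positive level. We build a multiset $\mathcal S_{c,q}$ for each $(c,q)$. Consider each touched pair $(J',Y)$ with $J'\subseteq J$. If the schedule visits branch $c$ of $Y$ during round $q$ of block $(x,b)$ of $J'$, add $S_{x,c-b}$ to $\mathcal S_{c,q}$.

Then $m(Y_{c,q,u})$ is at most the number of sets in $\mathcal S_{c,q}$ that contain $u$. By (∗), a round with $s_x$ slots adds at most one set, and that set has size $s_x$. So the added sets have total size at most $m(Y)B$. Their mean multiplicity over all $B$ triples $(c,q,u)$ is therefore at most $m(Y)$.

Apply Lemma 4 to each $\mathcal S_{c,q}$. Monotonicity and convexity give, for $0\le g<k$,
$$\mathbb E_{Y'\text{ child of }Y}\ \psi_g(m(Y'))\ge\psi_{g+1}(m(Y))-k^{-2}.$$
Iterating through $k$ levels, the mean of $\psi_0(m(Y))$ at level $j-k$ is at least $\psi_k(1)-1/k\ge1-17/k$. On nonnegative integers, $\psi_0$ is the indicator of zero. ∎

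For a visit $(p,t)$, the levels at which it lies in an active pair form an interval $\{i_0,\dots,H\}$. The visit serves at most one job from each of these levels, and no other jobs. We count the served jobs in two groups.

- **Jobs of level less than $i_0+k$.** There are at most $k$ per visit, and so at most $k\tau_H<9kW$ in total.
- **Jobs of level $j\ge i_0+k$.** Such a job belongs to a touched pair $(J,X)$. Its site lies in a level-$(j-k)$ descendant $Y$ with $m(Y)>0$. By Lemma 5, each touched pair accounts for at most $17B^j/k$ such jobs. Level $j$ has at most $B^{H-j}$ touched pairs. Summing over at most $H$ levels gives $17kW$.

So $\mathrm{OPT}\le26kW$. This proves Proposition 3. ∎

## 3. The algorithm

### 3.1 Setup

**Unit rewards.** Discard jobs with empty windows or zero reward, so that $\mathrm{OPT}\ge\pi_{\max}$. Guess the number $m^*$ of jobs in an optimal schedule. Replace job $v$ by $\lfloor2m^*\pi_v/\pi_{\max}\rfloor$ identical copies, each worth $\pi_{\max}/(2m^*)$. The optimal schedule keeps at least half its reward and now has at most $2(m^*)^2$ jobs. It therefore suffices to prove the following.

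**Proposition 6.** There is a deterministic polynomial-time algorithm with this guarantee. If some schedule serves $m\ge1$ jobs, the algorithm serves $\Omega(m/\sqrt{\Lambda\log\Lambda})$ jobs, where $\Lambda=\lceil\log(m+1)\rceil+4$.

Assume $n\ge16$. Let $V$ be the set of job locations, with points at distance zero identified.

**Orienteering oracle.** Given two locations $p,p'$ and a length bound $L\ge d(p,p')$, the algorithm of [BBCM04] finds in polynomial time a $p$–$p'$ walk of length at most $L$ that visits at least a third of the optimal number of jobs. Windows are ignored here.

This gives a 4-approximation for nonnegative rational job weights. Discard the jobs that no such walk reaches, round the weights down to multiples of $w_{\max}/(4n)$, and make copies.

**Atoms.** Cut the integers just before each release time and just after each deadline. Number the resulting intervals, called *atoms*, by $1,\dots,M$, where $M\le2n+1$. Let $\kappa(t)$ be the atom containing $t$. The window of $v$ consists of atoms $\alpha_v,\dots,\omega_v$, with $1<\alpha_v\le\omega_v<M$. Put $t_-=\min_v r_v-1$ and $t_+=\max_vD_v+1$.

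**Parameters.** Let $\nu=\lceil\log(n(2n+1))\rceil$, and note that $5\le\Lambda\le\nu$. The algorithm tries every possible $\Lambda$ and sets
$$\gamma=\left\lceil\frac{\nu\log\Lambda}{\Lambda}\right\rceil,\qquad K=4\nu,\qquad h=\lfloor K/\gamma\rfloor,\qquad k=\lceil\sqrt h\,\rceil .$$
Since $(\log x)/x$ decreases for $x\ge3$, we have $\log\nu\le\gamma\le\nu$. Also $2\le k=O(\sqrt{\Lambda/\log\Lambda})$.

**Portals and boxes.** A *portal* is an element of $V\times[M]$. A *frame* $F=(a,\lambda;z,\mu)$ is a pair of portals with $\lambda\le\mu$. Its *boxes* are the nested sets
$$B(F,L)=\{p\in V:d(a,p)+d(p,z)\le L\}\times\{\lambda,\dots,\mu\},\qquad L\ge d(a,z).$$
There are polynomially many boxes, and each has between $1$ and $2^\nu$ elements.

**Lemma 7.** For each frame $F$ and integer $0\le c\le K$, one can compute in polynomial time a set $C(F,c)$ of $O(2^c\nu^2)$ portals with the following property. For every $L$, the set $C(F,c)$ meets every box $B'$, of any frame, that satisfies $B'\subseteq B(F,L)$ and $|B'|\ge2^{-c}|B(F,L)|$.

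*Proof.* For $i=0,\dots,\nu$, let $B_i$ be the largest box of $F$ with at most $2^i$ elements, if there is one. Greedily choose a hitting set for all boxes $B'\subseteq B_i$ with $|B'|\ge2^{i-c-1}$. At each step some portal hits a $2^{-c-1}$ fraction of the remaining boxes, so $O(2^c\nu)$ portals suffice. Let $C(F,c)$ be the union over $i$.

Given $L$, the property follows from the index $i$ with $2^{i-1}<|B(F,L)|\le2^i$. ∎

Reversing time maps schedules, frames and boxes to those of the reversed instance. We run the algorithm on both instances and keep the better result. For the reversed instance we use the mirror images of the sets $C(F,c)$.

### 3.2 Plans

A plan is a tree of alternatives. At each node, the vehicle can either follow that node's route or handle its two children in order.

Formally, a *plan* is a finite tree in which each node $I$ is a leaf or has two ordered children $I0$ and $I1$. Each node carries a frame $F_I=(a_I,\lambda_I;z_I,\mu_I)$, states $\mathrm{in}_I=(a_I,\sigma_I)$ and $\mathrm{out}_I=(z_I,\phi_I)$, and a route. The times $\sigma_I$ and $\phi_I$ need not lie in atoms $\lambda_I$ and $\mu_I$. There are three requirements.

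**(P1)** We have $\mathrm{in}_I\preceq\mathrm{out}_I$. If $I$ is internal, then
$$\mathrm{in}_I\preceq\mathrm{in}_{I0},\qquad \mathrm{out}_{I0}\preceq\mathrm{in}_{I1},\qquad\mathrm{out}_{I1}\preceq\mathrm{out}_I,$$
$$\lambda_I\le\lambda_{I0}\le\mu_{I0}\le\lambda_{I1}\le\mu_{I1}\le\mu_I .$$

**(P2)** Each internal node has an integer *cost* $c_I\ge\gamma$, and the four portals of its children lie in $C(F_I,c_I)$. The costs on each root-to-leaf path sum to at most $K$.

In particular, the height is at most $h$. The *checkpoints* are the root, the leaves, and the nodes whose depth is divisible by $k$. For a non-root checkpoint $J$, let $J^+$ be its nearest proper ancestor that is a checkpoint. Job $v$ is *eligible* at $J$ if
$$\alpha_v\le\lambda_J\qquad\text{and}\qquad\mu_J\le\omega_v<\mu_{J^+}.$$
No job is eligible at any other node.

**(P3)** The *route* of $I$ is a schedule, possibly empty, of jobs eligible at $I$. Its states lie between $\mathrm{in}_I$ and $\mathrm{out}_I$ under $\preceq$, and its times lie in atoms $\lambda_I,\dots,\mu_I$.

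The *value* of a plan is the number of distinct jobs in its routes. Since the ranges $[\lambda_I,\mu_I]$ shrink down the tree, the definition of eligibility gives three facts.

- **(E1)** No job is eligible at both a node and a proper descendant of it.
- **(E2)** If $v$ is eligible at $J$, then at most $k$ nodes $I$ on the path from the root to $J$ have $\mu_I\le\omega_v$. Indeed, all such nodes lie strictly below $J^+$.
- **(E3)** Every eligible job has $\lambda\le\omega_v<\mu$, where $\lambda,\mu$ are the atoms of the root frame.

A *chain* is a sequence of plans that starts no earlier than $t_-$, in which consecutive roots $I,I'$ satisfy $\mathrm{out}_I\preceq\mathrm{in}_{I'}$ and $\mu_I\le\lambda_{I'}$.

Requirement (P2) will let us search plans in polynomial time. The next lemma shows that the requirements lose little.

**Lemma 8.** If some schedule serves $m$ jobs, then the instance or its reversal has a chain of total value $\Omega(m/\log\Lambda)$.

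*Proof.* Let $s_1\preceq\dots\preceq s_m$ be the states of the schedule. Add $s_0$ at the location of $s_1$ and time $t_-$, and $s_{m+1}$ at the location of $s_m$ and time $t_+$. For real $x$, let $s(x)=(p(x),t(x))$ be $s_j$, where $j$ is the integer in $[0,m+1]$ nearest to $x$, with ties rounded up.

For an interval $I=[x,y]$, define
$$\operatorname{Box}(I)=B\big((p(x),\kappa(t(x));\,p(y),\kappa(t(y))),\ t(y)-t(x)\big),\qquad f(I)=\log|\operatorname{Box}(I)|.$$
By the triangle inequality, $I'\subseteq I$ implies $\operatorname{Box}(I')\subseteq\operatorname{Box}(I)$. Also $0\le f\le\nu$, and $f(I)=0$ when $s$ is constant on $I$. Hence
$$\Phi(r)=\int_{\mathbb R}f([x,x+r])\,dx$$
is nondecreasing and at most $(m+r)\nu$.

*Step 1: a random hierarchy of intervals.* Put $\beta=1/(8\Lambda)$ and $\ell_i=2(m+1)(1/2-\beta)^i$ for $i\ge0$. Tile $\mathbb R$ by depth-0 intervals of length $\ell_0$, with a uniformly random shift. A depth-$i$ interval has length $\ell_i$. It consists of a *margin* of length $\beta\ell_i$ at each end and a *core* between them. If $i<\Lambda$, the two halves of the core are its children.

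For an interval $I$ of depth less than $\Lambda$, let $G$ range over the four margins of its children, and set
$$c_I=\gamma+\big\lceil f(I)-\min_G f(G)\big\rceil\le K/2 .$$

Place the $j$-th job at $x_j=j+u$, where $u$ is uniform in $[-1/4,1/4]$ and independent of the shift. Almost surely no $x_j$ is an endpoint of an interval or margin. The job *survives* if $x_j$ lies in the core of a depth-$\Lambda$ interval. This has probability $(1-2\beta)^{\Lambda+1}\ge1/2$.

Let $\operatorname{cost}(j)$ be the sum of $c_I$ over the intervals of depth less than $\Lambda$ that contain $x_j$. We bound its expectation using three observations.

- We have $c_I\le\gamma+1+\sum_G(f(I)-f(G))$, and every term is nonnegative.
- Given the shift, a depth-$i$ interval contains at most $2\ell_i$ of the points $x_j$ in expectation.
- The expected sum of $f(I)$ over depth-$i$ intervals is $2^i\Phi(\ell_i)/\ell_0$. For each of the four margins, the corresponding expected sum of $f(G)$ is $2^i\Phi(\beta\ell_{i+1})/\ell_0$.

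Since $2^i\ell_i\le\ell_0$, these give
$$\mathbb E\sum_j\operatorname{cost}(j)\le m\Lambda(\gamma+1)+8\sum_{i<\Lambda}\big(\Phi(\ell_i)-\Phi(\beta\ell_{i+1})\big).$$
Let $g=1+\lceil\log(1/\beta)\rceil$. Then $\beta\ell_{i+1}\ge\ell_{i+g}$, so by telescoping the last sum is at most $g\Phi(\ell_0)\le5gm\nu$. The expectation is therefore at most $m\Gamma$, where
$$\Gamma=\Lambda(\gamma+1)+40g\nu=O(\nu\log\Lambda).$$

Call a job *good* if it survives and has cost at most $4\Gamma$. The expected number of good jobs is at least $m/2-m/4$. Fix an outcome with at least $m/4$ good jobs.

*Step 2: frames and times.* For each interval $I=[x,y]$ with core $[x',y']$, we will choose
$$(a_I,\lambda_I)\in\operatorname{Box}([x,x']),\qquad (z_I,\mu_I)\in\operatorname{Box}([y',y]).$$
Set $\sigma_I=t(x)+d(p(x),a_I)$ and $\phi_I=t(y)-d(z_I,p(y))$. Any such choice satisfies
$$s(x)\preceq\mathrm{in}_I\preceq s(x')\preceq s(y')\preceq\mathrm{out}_I\preceq s(y),\tag{1}$$
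$$\kappa(t(x))\le\lambda_I\le\kappa(t(x'))\le\kappa(t(y'))\le\mu_I\le\kappa(t(y)).\tag{2}$$
These relations give (P1). With the triangle inequality they also give
$$\operatorname{Box}([x',y'])\subseteq B(F_I,\phi_I-\sigma_I)\subseteq\operatorname{Box}(I).$$

Choose the portals from the top down, arbitrarily at depth 0. Let $G$ be a margin of a child of $I$. Then $\operatorname{Box}(G)$ lies inside $B(F_I,\phi_I-\sigma_I)$ and has at least a $2^{-c_I}$ fraction of its size. By Lemma 7, we can choose the portal for $G$ from $C(F_I,c_I)$.

*Step 3: cutting the hierarchy into pieces.* Start a *piece* of generation 0 at each depth-0 interval, and grow it downward. Consider a node $I$ of the piece with depth less than $\Lambda$ in the hierarchy. Include its children if the costs from the piece's root through $I$ sum to at most $K$. Otherwise, make $I$ a leaf of this piece and also the root of a piece of the next generation.

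Every piece satisfies (P2). Since $c_I\le K/2$, a path accumulates cost more than $K/2$ between consecutive roots. So the path of a good job meets only generations at most $8\Gamma/K=O(\log\Lambda)$.

*Step 4: routes.* Say that $v$ *spans* $I$ if $\alpha_v\le\lambda_I$ and $\mu_I\le\omega_v$. This property passes to descendants.

A good job spans the depth-$\Lambda$ interval on its path, because $\ell_\Lambda\le1/8$ and so $s$ is constant there. No job spans a depth-0 interval. Indeed, its core is longer than $m+1$, so $x'\le0$ or $y'\ge m+1$, and then (2) gives $\lambda_I=1$ or $\mu_I=M$.

For a good job $v$, take the last interval on its path that it does not span. This interval is an internal node of exactly one piece. Let $J$ be the first checkpoint of that piece, along the path, that $v$ spans. It exists because leaves are checkpoints, and it is not the root.

Since $v$ does not span $J^+$, we have $\omega_v<\mu_{J^+}$ or $\alpha_v>\lambda_{J^+}$. In the first case $v$ is eligible at $J$. In the second case it is eligible at $J$ after time is reversed.

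Some generation and case account for $\Omega(m/\log\Lambda)$ good jobs. Keep these jobs, and reverse time if it is the second case. Put each kept job in the route of its node $J$, at its scheduled time. Its point $x_j$ lies in the core of $J$, so (1) and (2) give (P3).

Roots of the same generation have disjoint interiors. By (1) and (2), the pieces containing kept jobs therefore form a chain. ∎

### 3.3 Competing with one plan

**Lemma 9.** Given a frame $F=(a,\lambda;z,\mu)$ and a time $t$, one can compute in polynomial time a list of pairs (schedule, finish time $\phi$) with the following properties.

- Each schedule lies between $(a,t)$ and $(z,\phi)$, with $(a,t)\preceq(z,\phi)$. It serves only jobs with $\lambda\le\omega_v<\mu$.
- Let $P^*$ be any plan with root frame $F$, start time at least $t$, and finish time $\phi^*$. Some listed schedule has $\phi\le\phi^*$ and serves at least $\operatorname{value}(P^*)/(64ek)$ jobs.

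*Proof.* We define a score for plans, turn any plan of high score into a schedule, and then find a plan of high score.

**The score.** A *subplan* is the subtree below a node of a plan, with checkpoints and eligibility inherited from the plan. Let $N_v(P)$ be the number of routes of a subplan $P$ that contain $v$. For weights $w\in[0,1]^n$, define discounted weights
$$w^P_v=w_v(1-1/k)^{N_v(P)}.$$
Let $P$ have root $I$, and let $S$ be the set of jobs in the route of $I$. If $I$ is a leaf, set $\operatorname{sc}(P,w)=w(S)$. If it has child subplans $P_0$ and $P_1$, set
$$\operatorname{sc}(P,w)=w(S)+\operatorname{sc}(P_0,w)+\operatorname{sc}(P_1,w^{P_0})+\sum_{v:\ \omega_v\ge\mu_{I0}}\big(w_v-w_v^{P_0}\big).\tag{3}$$
The last term refunds the discount on jobs that the right child might still need.

By (E1), the occurrences of a job $v$ are ordered from left to right. When (3) is expanded, the $i$-th occurrence contributes $y=w_v(1-1/k)^{i-1}$ through its route. It also contributes $y/k$ to the refund at each node $I$ such that it lies in the subtree of $I0$ and $\mu_{I0}\le\omega_v$. By (E2) there are at most $k$ such nodes. Summing the geometric series gives
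$$\operatorname{sc}(P,w)\le2k\sum_vw_v\big(1-(1-1/k)^{N_v(P)}\big)\le2kn.\tag{4}$$

**From a plan to a schedule.** Mark each non-root checkpoint independently with probability $1/k$. Traverse the plan from its root:

- At a marked node, follow its route and skip its descendants.
- At an unmarked node, traverse its children, if any, in order.

After deleting repeated jobs, (P1) and (P3) show that this is a schedule between the root's two states.

With probability $1-(1-1/k)^{N_v(P)}$, some node whose route contains $v$ is marked. Take the leftmost such node. It has at most $k-1$ proper ancestors that can be marked, because $h\le k^2$. By (E1), their marks are independent of the marks on the nodes containing $v$. So they are all unmarked with conditional probability at least $(1-1/k)^{k-1}\ge1/e$.

By (4), the expected number of jobs served is at least
$$\operatorname{sc}(P,\mathbf 1)/(2ek).\tag{5}$$
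Given any partial assignment of marks, the probability of serving $v$ can be computed bottom-up in the tree. So the method of conditional expectations achieves (5) deterministically.

**Finding routes.** Put $\eta=2^{-h-7}$. Given a frame, a start time $t$, weights $w$ and a set of eligible jobs, we build a list of routes. It includes the empty route, with finish time $t+d(a,z)$.

Enumerate a first eligible job $v$, a last eligible job $v'$, and a target $X\in\{0,\eta,2\eta,\dots,n\}$. Run the orienteering oracle on the eligible jobs with endpoints $p_v$ and $p_{v'}$. Binary search on the length bound, up to $n$ times the diameter, for a walk of weight at least $X$. Start the resulting walk at time
$$\max\{t+d(a,p_v),\ \text{first time of atom }\lambda\}.$$
Keep it if it ends no later than the end of atom $\mu$. Its finish time is its end time plus $d(p_{v'},z)$.

This list has the following property.

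> (†) Suppose a route of weight $X^*$ satisfies (P3) between $(a,t)$ and $(z,\phi^*)$. Then some listed route finishes by $\phi^*$ and has weight at least $X^*/4-\eta$.

This is clear for the empty route. Otherwise, use the given route's first and last jobs, and round $X^*/4$ down to a target $X$. Let $L^*$ be the length of its walk from first job to last. The oracle reaches $X$ for every length bound at least $L^*$. So binary search ends with a successful bound at most $L^*$, even if the oracle is not monotone. Our walk starts no later and is no longer than the given one, which proves (†).

**The recursion.** The procedure $\operatorname{Solve}(F,t,w,i,\theta,b)$ returns a list of subplans with root frame $F=(a,\lambda;z,\mu)$ and start time $t$. Here $i$ is the depth, $b$ is the remaining cost budget, and $\theta$ is the $\mu$-value of the nearest proper checkpoint ancestor. The initial call is $\operatorname{Solve}(F,t,\mathbf 1,0,0,K)$.

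1. Build the route list for the jobs with $\alpha_v\le\lambda$ and $\mu\le\omega_v<\theta$. Each route gives a one-node subplan.

2. Put $\theta'=\mu$ if $k\mid i$, and $\theta'=\theta$ otherwise. Enumerate the integers $c\in[\gamma,b]$. For each, enumerate child frames $F_0=(a_0,\lambda_0;z_0,\mu_0)$ and $F_1=(a_1,\lambda_1;z_1,\mu_1)$ with portals in $C(F,c)$ and atoms ordered as in (P1). Then enumerate
$$P_0\in\operatorname{Solve}\big(F_0,\ t+d(a,a_0),\ w,\ i+1,\ \theta',\ b-c\big),$$
$$P_1\in\operatorname{Solve}\big(F_1,\ \phi(P_0)+d(z_0,a_1),\ w^{P_0},\ i+1,\ \theta',\ b-c\big),$$
where $\phi(\cdot)$ denotes finish time. Combine $P_0$ and $P_1$ with each route from step 1 if $k\mid i$, and with only the empty route otherwise. The new finish time is the larger of the route's finish time and $\phi(P_1)+d(z_1,z)$.

3. Group all these subplans by $\lfloor\log_{1+1/h}(1+\operatorname{sc}(P,w)/\eta)\rfloor$. Return one with the earliest finish time from each group.

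Step 3 replaces a subplan of score $s$ by one that finishes no later and has score at least $s/(1+1/h)-\eta$.

**Running time.** By (4), each returned list has $O(\nu^2)$ entries. For each $c$, step 2 therefore makes $O(2^{4c}\nu^{10})$ recursive calls. Since $c\ge\gamma\ge\log\nu$, this is at most $2^{Ac}$ for an absolute constant $A$. The total number of calls satisfies
$$T(b)\le1+\sum_{c=\gamma}^b2^{Ac}\,T(b-c).$$
As $\gamma\ge2$, induction gives $T(b)\le2^{(A+1)b}$. So $T(K)=n^{O(1)}$. Because $2^h=n^{O(1)}$, each call does polynomial additional work on numbers of polynomial bit length.

**Quality.** For a node $I$ of $P^*$, let $O_I$ be the set of jobs in the routes of its subtree, and let $n_I$ be the number of nodes in that subtree. Put $\rho_i=\frac14(1+1/h)^{-(h+1-i)}$.

*Claim.* Let $I$ have depth $i$. Call $\operatorname{Solve}$ with frame $F_I$, any start time at most $\sigma_I$, any $w\in[0,1]^n$, and the values of $\theta$ and $b$ determined by the ancestors of $I$. Then some returned subplan finishes by $\phi_I$ and has score at least $\rho_iw(O_I)-2\eta n_I$.

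We argue from the leaves up. For a leaf, the claim follows from (†) and the guarantee of step 3.

For an internal node, consider the iteration that uses its cost and its children's frames. Induction and (P1) supply $P_0$, which finishes by $\phi_{I0}$. They then supply $P_1$, for the weights $w^{P_0}$, which finishes by $\phi_{I1}$. Add the route that (†) supplies for the route of $I$, or the empty route if $k\nmid i$. The combined subplan finishes by $\phi_I$.

Every $v\in O_{I1}$ has $\omega_v\ge\lambda_{I1}\ge\mu_{I0}$. So the refund in (3) is at least $w(O_{I1})-w^{P_0}(O_{I1})\ge0$. Let $S^*$ be the set of jobs in the route of $I$. The combined score is at least
$$\frac{w(S^*)}4+\rho_{i+1}\big(w(O_{I0})+w^{P_0}(O_{I1})\big)+\big(w(O_{I1})-w^{P_0}(O_{I1})\big)-\eta(2n_I-1).$$
Since $\rho_{i+1}\le1/4$, this is at least $\rho_{i+1}w(O_I)-\eta(2n_I-1)$. Step 3 now gives the claim.

At the root, $\rho_0\ge1/16$ and $2\eta n_I\le1/32$. So some returned plan finishes by $\phi^*$ and has score at least $\operatorname{value}(P^*)/32$. (If the value is zero, use that scores are nonnegative.) Convert every returned plan into a schedule. The lemma follows from (5) and (E3). ∎

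### 3.4 Joining the schedules

We maintain a table indexed by $(z,\mu,j)\in V\times[M]\times\{0,\dots,n\}$. An entry stores a schedule of $j$ jobs, all with $\omega_v<\mu$, and a time at which it then reaches $z$. Among the candidates generated for an entry, we keep the earliest.

Process the frames $F=(a,\lambda;z,\mu)$ with $\lambda<\mu$ in increasing order of $\mu$. For each frame, generate candidates in two ways.

- Apply Lemma 9 with start time $t_-$.
- For each stored entry $(z',\mu',j')$ with $\mu'\le\lambda$ and time $\phi'$, apply Lemma 9 with start time $\phi'+d(z',a)$. Append each result to the stored schedule.

The appended jobs have $\omega_v\ge\lambda\ge\mu'$, so no job is counted twice. The table has polynomial size, and we output its largest schedule.

Take the chain from Lemma 8 and delete its plans of value zero. By (E3), every remaining root has $\lambda<\mu$. Induction along the chain, using Lemma 9, shows that the table has an entry at each plan's exit portal with two properties. Its time is no later than that plan's finish time. It serves at least a $1/(64ek)$ fraction of the value of the chain so far.

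The output therefore serves
$$\Omega\!\left(\frac{m}{k\log\Lambda}\right)=\Omega\!\left(\frac m{\sqrt{\Lambda\log\Lambda}}\right)$$
jobs. This proves Proposition 6 and Theorem 1. ∎

## 4. Service times and predictions

In the model of Chawla and Christou [CC23], a job is served when the vehicle idles at its location for $S$ consecutive steps inside its window. This reduces exactly to our model. Add $S$ to every distance between distinct locations, subtract $S$ from every deadline, and interpret each time as the start of a service period.

Their online algorithm with predictions uses an offline algorithm for this problem as a black box. Theorem 1 can therefore replace the factor $\log\min\{\Delta,L_{\max}\}$ in their competitive ratio by $\sqrt{\log n\log\log n}$, where $n$ is the number of predicted requests.

In the other direction, the tour of Section 2.3 idles for one step at every site. So Theorem 2 also holds with their unit service times. With perfect predictions their problem is the offline problem, so these computational lower bounds apply even when the predictions have no error.
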